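\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dist}{dist}

\title{Deterministic Approximate Counting of Colorings of Triangle-Free Graphs and of Edge Colorings via Weighted Bochner Inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

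\begin{abstract}
We prove that the partition function of the anti-ferromagnetic $q$-state Potts model has no zeros in a fixed complex neighborhood of $[0,1]$ for two classes of graphs. The first consists of the triangle-free graphs of maximum degree at most $\Delta$, when $q\ge 1.31\Delta+C$. The second consists of the line graphs of simple graphs of maximum degree at most $d$, when $q\ge \frac94 d+C$. Here $C$ is an absolute constant. The best published bounds had leading terms $1.763\Delta$ and $3d$.

In both cases we also obtain strong spatial mixing, and a \emph{deterministic} polynomial time algorithm to approximate the number of proper colorings. The main tool is a Bochner inequality for the Glauber dynamics in which the vertices carry summable weights.
\end{abstract}

\section{Introduction}

How many colors are needed before the proper $q$-colorings of a graph of maximum degree $\Delta$ can be counted approximately in polynomial time? The conjectured answer is $\Delta+1$. For even $q<\Delta$ the problem is \textsc{NP}-hard, and it remains so on triangle-free graphs~\cite{GSV}.

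Randomized algorithms have recently moved much closer to this threshold. Yang~\cite{Yang} showed that the Glauber dynamics mixes rapidly when $q\ge(1+1/e+\gamma)\Delta$, for any $\gamma>0$ and large $\Delta$. Chen and Liu~\cite{CL} reached $(1+\gamma)\Delta$ on graphs of girth at least five, and Haqi~\cite{Haqi} reached $\Delta+5$ on line graphs, improving on~\cite{WZZ}. All three proofs establish a spectral gap by means of a Bochner inequality. A spectral gap alone is not known to give a deterministic polynomial time algorithm. In this paper we develop a form of the Bochner method that does give one, and that excludes complex zeros as well.

\paragraph{The Potts model and its zeros.}
For a graph $G=(V,E)$, a positive integer $q$ and $w\in\mathbb{C}$, let
\[
Z_G(q;w):=\sum_{\sigma:V\to[q]}w^{m(\sigma)},
\]
where $m(\sigma)$ counts the edges whose endpoints have the same color. Thus $Z_G(q;0)$ is the number of proper colorings, and $w\in[0,1]$ is the anti-ferromagnetic regime. Suppose that one open set containing $[0,1]$ is free of zeros for all graphs in a class of bounded degree. Then Barvinok's interpolation method~\cite{Barvinok}, as refined by Patel and Regts~\cite{PR}, approximates $Z_G(q;w)$ deterministically on the whole interval.

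For general graphs such a set was found for $q\ge e\Delta+1$ in~\cite{BDPR}, for $q\ge2\Delta$ by Liu, Sinclair and Srivastava~\cite{LSS}, and for $q\ge1.998\Delta$ by Bencs, Berrekkal and Regts~\cite{BBR}. Chen, Feng, Guo, Zhang and Zou~\cite{CFGZZ} then gave a deterministic algorithm based on a property called coupling independence, and Shao and Shi~\cite{SS} showed that the same property excludes zeros. With the coupling of Carlson and Vigoda~\cite{CV}, both results apply when $q\ge1.809\Delta$ and $\Delta\ge125$.

\paragraph{The $1.763\Delta$ and $3d$ bounds.}
Let $\alpha^*\approx1.763$ be the solution of $\alpha=e^{1/\alpha}$. On triangle-free graphs, strong spatial mixing for $q\ge\alpha\Delta+O(1)$ with $\alpha>\alpha^*$ goes back to Goldberg, Martin and Paterson~\cite{GMP} and to Gamarnik, Katz and Misra~\cite{GKM}. Absence of zeros in the same range was proved in~\cite{LSS}, and the authors of~\cite{BBR} ask whether this range can be enlarged. Far fewer colors suffice on trees~\cite{CLMM}, but a triangle-free graph may contain very many $4$-cycles, and the tree recursion then no longer applies.

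For edge colorings of a graph of maximum degree $d$, Chen, Wang, Zhang and Zhang~\cite{CWZZ} gave a deterministic algorithm for $q\ge3d$. They also proved strong spatial mixing on trees for $q>(3+o(1))d$.

\paragraph{Our contributions.}
We lower both bounds substantially.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ with the following property. Let the integer $q$ and the class $\cG$ be as in one of these two cases:
\begin{itemize}
\item[(a)] $\cG$ consists of the triangle-free graphs of maximum degree at most $\Delta$, where $\Delta\ge2$ and $q\ge1.31\Delta+C$;
\item[(b)] $\cG$ consists of the line graphs of simple graphs of maximum degree at most $d$, where $d\ge2$ and $q\ge\frac94d+C$.
\end{itemize}
Then there is an open set $\mathcal U\subset\mathbb{C}$ containing $[0,1]$ such that $Z_G(q;w)\ne0$ for all $G\in\cG$ and $w\in\mathcal U$.
\end{theorem}

\begin{corollary}\label{cor:alg}
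Fix $q$ and $\cG$ as in Theorem~\ref{thm:main}, and a rational $w\in[0,1]$. There is a deterministic algorithm that, given an $n$-vertex graph $G\in\cG$ and $\varepsilon>0$, computes $Z_G(q;w)$ within a factor $e^{\pm\varepsilon}$ in time polynomial in $n/\varepsilon$.
\end{corollary}

The passage from Theorem~\ref{thm:main} to Corollary~\ref{cor:alg} is the interpolation method~\cite{Barvinok,PR}; for this polynomial it is carried out in the proof of~\cite[Corollary~1]{BDPR}. Our argument also gives strong spatial mixing.

\begin{theorem}\label{thm:ssm}
Let $q$ and $\cG$ be as in Theorem~\ref{thm:main}. There are $K'>0$ and $\rho'<1$ such that the following holds for all $G\in\cG$ and $w\in[0,1]$. If two precolorings of the same vertex set agree at all vertices at distance less than $R$ from an uncolored vertex $o$, then the two conditional laws of the color of $o$ have total variation distance at most $K'(\rho')^{R}$. In case (a), $K'$ and $\rho'$ are absolute constants.
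\end{theorem}

Case (a) answers the question from~\cite{BBR} mentioned above, with no restriction on $4$-cycles. In case (b) the line graph has maximum degree up to $\Delta=2d-2$, so the bound reads $q\ge\frac98\Delta+O(1)$. Theorem~\ref{thm:ssm} cannot hold there with fewer than $2d-1$ colors, since a precoloring could then leave an edge without an available color.

We do not reach the conjectured threshold $\Delta+1$, and we obtain no new bound for general graphs.

\paragraph{Organization and conventions.}
Section~\ref{sec:setup} reduces the theorems to a single weighted inequality and explains how we prove it. Section~\ref{sec:pair} treats two adjacent vertices. This is enough for line graphs, which we handle in Section~\ref{sec:line}. Section~\ref{sec:refined} contains the additional estimates needed for triangle-free graphs, and Section~\ref{sec:tf} completes the proof. All graphs are finite and simple. The constants implicit in $O(\cdot)$ are absolute, and we use $0^0=1$.

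\section{Setup and outline of the approach}\label{sec:setup}

\subsection{Definitions and the expanded theorem}

Fix $q$ and $w\in[0,1]$, and put $t:=1-w$. An \emph{instance} is a graph $G=(V,E)$ together with a function $\phi_v:[q]\to[0,1]$ for each $v\in V$. Its Gibbs measure is
\[
\mu(\sigma)\propto w^{m(\sigma)}\prod_{v\in V}\phi_v(\sigma_v).
\]
The instance has \emph{slack} $s$ if
\begin{equation}\label{eq:slack}
\sum_{c\in[q]}\phi_v(c)\ge\deg(v)+s\qquad\text{for all }v\in V.
\end{equation}
We always assume $s\ge10$ and write $\delta:=1/s$. Greedy coloring shows that $\mu$ is well defined. On a fixed graph, condition~\eqref{eq:slack} is preserved under convex combinations of the functions $\phi_v$.

Precolorings fit into this framework. Let $G$ have maximum degree at most $\Delta$, and let $\tau:\Lambda\to[q]$ be any map on a set $\Lambda\subseteq V$. On $G-\Lambda$ put $\phi_v(c):=w^{j}$, where $j$ is the number of neighbors of $v$ in $\Lambda$ with color $c$. This instance has slack $q-\Delta$. We denote its Gibbs measure by $\mu^\tau$. It is the Potts measure conditioned on $\tau$ whenever that conditioning makes sense.

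Let $n_v(c)$ be the number of neighbors of $v$ that have color $c$ in $\sigma$. Given all other colors, $v$ has color $c$ with probability
\begin{equation}\label{eq:pi}
\pi_v(c):=\frac{\phi_v(c)w^{n_v(c)}}{A_v},\qquad\text{where }A_v:=\sum_{c'\in[q]}\phi_v(c')w^{n_v(c')}.
\end{equation}
As $1-w^n\le n$, we have $A_v\ge s$, and so $\pi_v(c)\le\delta\phi_v(c)\le\delta$.

We work in the real Hilbert space $L^2(\mu)$, with inner product $\ip{\cdot}{\cdot}$ and norm $\|\cdot\|$. Let $\E_v$ be the conditional expectation given all colors except $\sigma_v$, and put
\[
Q_v:=I-\E_v,\qquad \cL:=\sum_{v\in V}Q_v.
\]
Each $Q_v$ is an orthogonal projection, and $-\cL$ generates the Glauber dynamics. This chain is irreducible. That is clear for $w>0$, and for $w=0$ it is the standard fact that list colorings with at least $\deg(v)+2$ colors at each $v$ are connected by single-vertex recolorings (cf.~\cite{Jerrum}). Hence every function of mean zero lies in the image of $\cL$.

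\begin{definition}\label{def:coercive}
Let $K\ge1$ and $\rho\in(0,1)$. An instance is \emph{$(K,\rho)$-coercive} if for every vertex $o$ there is $\omega:V\to[0,\infty)$ such that
\begin{equation}\label{eq:weights}
\omega(o)\ge1,\qquad \sum_{v:\,\dist(v,o)\ge R}\omega(v)\le K\rho^R\quad\text{for all integers }R\ge0,
\end{equation}
and such that for all $g\in L^2(\mu)$,
\begin{equation}\label{eq:coercive}
\sum_{v\in V}\omega(v)\|Q_vg\|^2\le K\sum_{v\in V}\omega(v)\ip{Q_vg}{\cL g}.
\end{equation}
\end{definition}

\begin{theorem}\label{thm:expanded}
There is an absolute constant $C\ge10$ such that the following holds for all $q$ and all $w\in[0,1]$.
\begin{itemize}
\item[(a)] Every instance with slack $0.31\Delta+C$ on a triangle-free graph of maximum degree at most $\Delta$ is $(2500,\,0.999)$-coercive.
\item[(b)] Every instance with slack $d/4+C$ on the line graph of a simple graph of maximum degree at most $d$ is $(K,\rho)$-coercive, where $K$ and $\rho$ depend only on $d$.
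\end{itemize}
\end{theorem}

Before turning to its proof, we derive the results of the introduction from it. The first step is to convert~\eqref{eq:coercive} into a bound on covariances.

\begin{lemma}\label{lem:cov}
Consider a $(K,\rho)$-coercive instance, a vertex $o$ and the corresponding weights $\omega$. If $\psi$ depends only on $\sigma_o$ and $F$ is arbitrary, then
\[
|\Cov(\psi,F)|\le K\|\psi\|\Big(\sum_{v\in V}\omega(v)\|Q_vF\|^2\Big)^{1/2}.
\]
\end{lemma}

\begin{proof}
Choose $g$ with $\cL g=F-\E F$. Then $\ip{Q_vg}{\cL g}=\ip{Q_vg}{Q_vF}$. So \eqref{eq:coercive} and the Cauchy--Schwarz inequality give
\[
\|Q_og\|^2\le\sum_v\omega(v)\|Q_vg\|^2\le K^2\sum_v\omega(v)\|Q_vF\|^2.
\]
Since $Q_v\psi=0$ for $v\ne o$, we have $\Cov(\psi,F)=\ip{\cL\psi}{g}=\ip{\psi}{Q_og}$. The lemma follows.
\end{proof}

Write $W_1$ for the Wasserstein distance with respect to the Hamming metric. We use the following special case of the transfer theorem of Shao and Shi.

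\begin{theorem}[{\cite[Section~3]{SS}}]\label{thm:SS}
Let $\Delta\ge2$ and $q\ge\Delta+1$. Let $\cG$ be a class of graphs of maximum degree at most $\Delta$ that is closed under taking induced subgraphs. Suppose there is a constant $M$ such that $W_1(\mu^{\tau_0},\mu^{\tau_1})\le M$ for all $G\in\cG$, all $w\in[0,1]$, all $\Lambda\subseteq V(G)$ and all $\tau_0,\tau_1:\Lambda\to[q]$ that differ at one vertex. Then there is an open set $\mathcal U\supset[0,1]$ on which $Z_G(q;\cdot)$ has no zeros for any $G\in\cG$.
\end{theorem}

The hypothesis on $W_1$ is what is meant by \emph{coupling independence}.

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:ssm}]
In case (b) put $\Delta:=2d-2$. In both cases $\cG$ is closed under taking induced subgraphs. The slack $s=q-\Delta$ is at least the one required in Theorem~\ref{thm:expanded}, and $\Delta\delta\le8$.

Let $\tau_0,\tau_1:\Lambda\to[q]$, and let $\phi^0,\phi^1$ be the associated functions on $G-\Lambda$. For $\theta\in[0,1]$, the instance $\phi^\theta:=(1-\theta)\phi^0+\theta\phi^1$ also has slack $s$. It is therefore $(K,\rho)$-coercive, with $K$ and $\rho$ independent of $G$, $w$, $\theta$ and the precolorings. Let $\mu_\theta$ be its Gibbs measure. This measure is continuous in $\theta\in[0,1]$, and its support is the same for all $\theta\in(0,1)$. For such $\theta$ and any function $F$ on $[q]^{V\setminus\Lambda}$,
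\begin{equation}\label{eq:derivative}
\frac{\mathrm d}{\mathrm d\theta}\,\E_{\mu_\theta}F=\Cov_{\mu_\theta}\Big(F,\sum_{v\notin\Lambda}\psi_v\Big),\qquad\text{where }\psi_v(\sigma):=\frac{\phi_v^1(\sigma_v)-\phi_v^0(\sigma_v)}{\phi_v^\theta(\sigma_v)}.
\end{equation}
The function $\psi_v$ vanishes unless $v$ has a neighbor at which $\tau_0$ and $\tau_1$ differ.

We have $\mu_\theta(\sigma_v=c)\le\delta\phi_v^\theta(c)$ and $\min(\theta,1-\theta)\,|\phi^1_v-\phi^0_v|\le\phi^\theta_v$. Moreover $\phi_v^0$ and $\phi^1_v$ differ at no more than $2\Delta$ colors. Hence, in $L^2(\mu_\theta)$,
\[
\|\psi_v\|^2\le\frac{2\Delta\delta}{\min(\theta,1-\theta)}\le B(\theta)^2,\qquad\text{where }B(\theta):=\frac{4}{\sqrt{\min(\theta,1-\theta)}}.
\]
Note that $\int_0^1B(\theta)\,\mathrm d\theta=8\sqrt2<12$.

Suppose first that $\tau_0$ and $\tau_1$ differ at one vertex, and let $F$ be $1$-Lipschitz for the Hamming metric. Then $\|Q_uF\|\le1$ for all $u$. By Lemma~\ref{lem:cov} with root $v$, we get $|\Cov(\psi_v,F)|\le K^{3/2}B(\theta)$. At most $\Delta$ of the $\psi_v$ are nonzero. Integrating~\eqref{eq:derivative} and using Kantorovich duality, we obtain
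\[
W_1(\mu^{\tau_0},\mu^{\tau_1})\le12\Delta K^{3/2}.
\]
Theorem~\ref{thm:main} now follows from Theorem~\ref{thm:SS}.

Suppose next that $\tau_0$ and $\tau_1$ agree at all vertices at distance less than $R$ from $o\notin\Lambda$, where $R\ge1$. Let $F$ be the indicator of an event that depends only on $\sigma_o$, and put $\Psi:=\sum_v\psi_v$. Then $Q_u\Psi=Q_u\psi_u$. This has norm at most $B(\theta)$, and it vanishes unless $u$ is at distance at least $R-1$ from $o$ in $G$, and hence also in $G-\Lambda$. Lemma~\ref{lem:cov} with root $o$ gives
\[
|\Cov(F,\Psi)|\le K^{3/2}\rho^{(R-1)/2}B(\theta).
\]
Integrating~\eqref{eq:derivative} proves Theorem~\ref{thm:ssm}.
\end{proof}

\subsection{Outline of the proof and further notation}

With $\omega\equiv1$, inequality~\eqref{eq:coercive} reads $\ip g{\cL g}\le K\|\cL g\|^2$. This is the integrated Bochner inequality, and it is equivalent to a lower bound on the spectral gap; see~\cite{BCDP} and, in the context of counting,~\cite{GJMPPS}. Inserting weights in order to control the solution of $\cL g=F-\E F$ near one point is an idea in the spirit of Combes and Thomas~\cite{CT} and of Helffer and Sj\"ostrand~\cite{HS}. Slowly varying weights can be treated as a perturbation of constant ones. Ours have to be \emph{summable}, so on a tree they must drop by a factor of about $\Delta$ along each edge. We therefore prove~\eqref{eq:coercive} directly.

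Fix $g$. If $u$ and $v$ are distinct and not adjacent, then $Q_u$ and $Q_v$ commute, so $\ip{Q_vg}{Q_ug}=\|Q_uQ_vg\|^2$. Writing $N[v]:=N(v)\cup\{v\}$, we get
\begin{equation}\label{eq:expand}
\ip{Q_vg}{\cL g}=\|Q_vg\|^2+S_v+\sum_{u\in N(v)}\ip{Q_vg}{Q_ug},\qquad\text{where }S_v:=\sum_{u\notin N[v]}\|Q_uQ_vg\|^2.
\end{equation}
Only the terms with $u\in N(v)$ can be negative. To describe them, let $\sigma^{v\to c}$ be $\sigma$ with $v$ recolored by $c$, and define a random vector $D_v\in\mathbb{R}^q$ by
\[
D_v(c):=\pi_v(c)\,(Q_vg)(\sigma^{v\to c}).
\]
We set $D_v(c):=0$ if $\pi_v(c)=0$, and we omit such colors from sums in which we divide by $\pi_v(c)$. Write $x\cdot y$ and $|x|$ for the Euclidean inner product and norm on $\mathbb{R}^q$. Then
\begin{equation}\label{eq:Dnorm}
\E\sum_c\frac{D_v(c)^2}{\pi_v(c)}=\|Q_vg\|^2,\qquad\text{and hence}\qquad\E|D_v|^2\le\delta\|Q_vg\|^2.
\end{equation}

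In Section~\ref{sec:pair} we show that for an edge $uv$, the term $\ip{Q_vg}{Q_ug}$ is at least $t\,\E[D_v\cdot D_u]$, up to an error of order $\delta^2$. This is a version, valid at all temperatures, of the separation into same-color and different-color terms used in~\cite{Haqi,LO,Yang}.

In a line graph the terms $D_v\cdot D_u$ can be grouped by cliques. With constant weights each clique contributes a square, which is the source of positivity in~\cite{Haqi}. With summable weights we have to complete the square, and the cost of doing so gives the constant $\frac94$.

In a triangle-free graph we group the terms by stars, as Chen and Liu~\cite{CL} and Li and Oveis Gharan~\cite{LO} do for constant weights. We prove an \emph{asymmetric} inequality for each star (Proposition~\ref{prop:star}). The center $v$ pays with three fifths of $\|Q_vg\|^2$. Each neighbor $u$ pays with a little less than a $1/\deg(v)$ share of $\frac25\|Q_ug\|^2+S_u$. These shares are the transition probabilities of simple random walk, so a damped Green's function of that walk is a suitable weight. In particular, we never need to know how many common neighbors two vertices have.

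It is essential here that we do not discard $S_u$. The vertex $v$ interacts with $u$ through a color $c$ only when $c$ is available at $v$. If many neighbors of $v$ are likely to take the color $c$, then this event is unlikely, and a function concentrated on it must have a large Dirichlet form. Lemma~\ref{lem:hardy} makes this precise.

\section{A basic bound for two adjacent vertices}\label{sec:pair}

\begin{lemma}\label{lem:pair}
There is an absolute constant $C_0$ such that for every instance with slack $s\ge10$, every edge $uv$ and every $g$,
\[
\ip{Q_vg}{Q_ug}\ge t\,\E[D_v\cdot D_u]-C_0\delta^2\big(\|Q_vg\|^2+\|Q_ug\|^2\big).
\]
\end{lemma}

\begin{proof}
It suffices to prove the inequality after conditioning on all colors except $x:=\sigma_v$ and $y:=\sigma_u$. All expectations and norms below refer to this conditional measure. Let $a$ and $b$ be the laws that $x$ and $y$ would have if the edge $uv$ were deleted. Then $a(c),b(c)\le\delta$ for all $c$. The pair $(x,y)$ has law $a(x)b(y)k(x,y)/z$, where
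\[
k(x,y):=1-t\one_{x=y},\qquad z:=1-t\sum_ca(c)b(c)\in[1-\delta,1].
\]
In particular $x$ has law $a(1-tb)/z\ge(1-\delta)a$, and likewise the law of $y$ is at least $(1-\delta)b$.

Let $p=p(x)$ and $r=r(y)$ have mean zero. Then $\sum_ca(c)p(c)=t\sum_ca(c)b(c)p(c)$, which is at most $\delta(\sum_ca(c)p(c)^2)^{1/2}$ in absolute value. The analogous bound holds for $r$. Since
\[
z\ip pr=\Big(\sum_ca(c)p(c)\Big)\Big(\sum_cb(c)r(c)\Big)-t\sum_ca(c)b(c)p(c)r(c)
\]
and $ab\le\delta\sqrt{ab}$, we obtain
\begin{equation}\label{eq:corr}
\Big|\ip pr+\frac tz\sum_ca(c)b(c)p(c)r(c)\Big|\le2\delta^2\|p\|\|r\|,\qquad|\ip pr|\le2\delta\|p\|\|r\|.
\end{equation}
The second inequality implies $\|\E_ur\|\le2\delta\|r\|$ and $\|\E_vp\|\le2\delta\|p\|$.

We may assume that $g$ has mean zero. Take $p:=\E_ug$ and $r:=\E_vg$, and put
\[
f:=Q_vg=g-r,\quad h:=Q_ug=g-p,\quad\bar f:=\E_uf=p-\E_ur,\quad\bar h:=\E_vh=r-\E_vp.
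\]
Here $\bar f$ is a function of $x$ and $\bar h$ is a function of $y$, and both have mean zero. The last two identities give $\|p\|+\|r\|\le2(\|f\|+\|h\|)$. Using $f=h+p-r$ and $\ip ph=0$, we find
\[
\ip fh=\|h\|^2-\ip r{\bar h}=\|h\|^2-\|\bar h\|^2-\ip p{\bar h}\ge-\ip{\bar f}{\bar h}-\ip{\E_ur}{\bar h}.
\]
By~\eqref{eq:corr}, $|\ip{\E_ur}{\bar h}|\le4\delta^2\|r\|\|h\|$. Applying the first inequality in~\eqref{eq:corr} to $\bar f$ and $\bar h$, we conclude that
\begin{equation}\label{eq:pairmid}
\ip fh\ge\frac tz\sum_ca(c)b(c)\bar f(c)\bar h(c)-O(\delta^2)\big(\|f\|^2+\|h\|^2\big).
\end{equation}

It remains to compare the sum with $\E[D_v\cdot D_u]$. Define vectors $X_y,Y_x\in\mathbb{R}^q$ by
\[
X_y(c):=a(c)k(c,y)f(c,y),\qquad Y_x(c):=b(c)k(x,c)h(x,c),
\]
where $f$ and $h$ are taken to be $0$ off the support. Then
\begin{equation}\label{eq:XY}
\sum_yb(y)|X_y|^2\le\delta\|f\|^2,\qquad\sum_xa(x)|Y_x|^2\le\delta\|h\|^2.
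\end{equation}
We compare both quantities with $M:=\sum_{x,y}a(x)b(y)\,X_y\cdot Y_x$.

First, we have
\[
(1-tb(c))\,a(c)\bar f(c)=\sum_yb(y)X_y(c),\qquad(1-ta(c))\,b(c)\bar h(c)=\sum_xa(x)Y_x(c).
\]
By~\eqref{eq:XY} and the Cauchy--Schwarz inequality it follows that
\[
\frac1z\sum_ca(c)b(c)\bar f(c)\bar h(c)=M+O(\delta^2)\|f\|\|h\|.
\]

Second, $D_v=X_y/(1-ta(y))$ and $D_u=Y_x/(1-tb(x))$. Thus $\E[D_v\cdot D_u]$ arises from $M$ by multiplying the term $(x,y)$ by $k(x,y)(1+O(\delta))$. By~\eqref{eq:XY}, the factors $1+O(\delta)$ change the sum by $O(\delta^2)\|f\|\|h\|$. The factor $k$ affects only the terms with $x=y$, and by~\eqref{eq:XY} again,
\[
\sum_ca(c)b(c)|X_c||Y_c|\le\Big(\delta\sum_cb(c)|X_c|^2\Big)^{1/2}\Big(\delta\sum_ca(c)|Y_c|^2\Big)^{1/2}\le\delta^2\|f\|\|h\|.
\]
Hence $\E[D_v\cdot D_u]=M+O(\delta^2)\|f\|\|h\|$ as well. Together with~\eqref{eq:pairmid} this proves the lemma.
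\end{proof}

\section{Proof of the expanded theorem for line graphs}\label{sec:line}

\begin{proof}[Proof of Theorem~\ref{thm:expanded}(b)]
Let $G$ be the line graph of a simple graph $H$ of maximum degree at most $d$. We denote vertices of $H$ by $a,b$, and edges of $H$, that is, vertices of $G$, by $e,f$. We may take $s=d/4+C$, so that $d\delta\le4$. We assume $C\ge20C_0+10$.

Fix the root $o$, let $a_0$ be one of its endpoints, and put $\rho:=1-1/(2d)$. Let $\mathcal W_k(a)$ be the number of walks of length $k$ from $a_0$ to $a$ in $H$. Define
\[
\gamma_a:=\sum_{k\ge0}(\rho/d)^k\,\mathcal W_k(a),\qquad\omega(ab):=\gamma_a+\gamma_b.
\]
Then $\omega(o)\ge1$ and
\begin{equation}\label{eq:super}
\sum_{b\in N_H(a)}\gamma_b\le\frac d\rho\,\gamma_a\qquad\text{for all }a.
\end{equation}
An edge at distance at least $R$ from $o$ in $G$ has both endpoints at distance at least $R-1$ from $a_0$ in $H$. Since $\sum_a\mathcal W_k(a)\le d^k$, these edges have total weight at most $d\rho^{R-1}/(1-\rho)\le4d^2\rho^R$. This verifies~\eqref{eq:weights} for any $K\ge4d^2$.

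Fix $g$ and put $\mathcal N:=\sum_e\omega(e)\|Q_eg\|^2$. We apply Lemma~\ref{lem:pair} to each adjacent pair in~\eqref{eq:expand} and drop the terms $S_e\ge0$. Each $f$ has at most $2d$ neighbors in $G$, and by~\eqref{eq:super} their total weight is at most $(d+d/\rho)\omega(f)\le3d\,\omega(f)$. The error terms therefore add up to at most $5C_0d\delta^2\mathcal N\le20C_0\delta\mathcal N$. Two adjacent vertices of $G$ share exactly one vertex of $H$, so
\begin{equation}\label{eq:line}
\sum_e\omega(e)\ip{Q_eg}{\cL g}\ge(1-20C_0\delta)\mathcal N+t\,\E\sum_a\Gamma_a,\qquad\text{where }\Gamma_a:=\sum_{\substack{e,f\ni a\\e\ne f}}\omega(e)\,D_e\cdot D_f.
\end{equation}

Put $Y_a:=\sum_{e\ni a}D_e$ and $X_a:=\sum_{b\in N_H(a)}\gamma_bD_{ab}$. Then
\[
\Gamma_a=\gamma_a|Y_a|^2+X_a\cdot Y_a-\sum_{e\ni a}\omega(e)|D_e|^2.
\]
If $\gamma_a>0$, we complete the square and then use the Cauchy--Schwarz inequality and~\eqref{eq:super}. This gives
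\[
\gamma_a|Y_a|^2+X_a\cdot Y_a\ge-\frac{|X_a|^2}{4\gamma_a}\ge-\frac d{4\rho}\sum_{b\in N_H(a)}\gamma_b|D_{ab}|^2.
\]
If $\gamma_a=0$, then $X_a=0$ by~\eqref{eq:super}, and the resulting bound is trivial. Summing over $a$ and using~\eqref{eq:Dnorm}, we get
\[
\E\sum_a\Gamma_a\ge-\Big(\frac d{4\rho}+2\Big)\sum_e\omega(e)\,\E|D_e|^2\ge-\Big(\frac d4+3\Big)\delta\mathcal N.
\]
Since $t\le1$, the right-hand side of~\eqref{eq:line} is at least $\big(1-\delta(d/4+3+20C_0)\big)\mathcal N\ge\delta\mathcal N$. So~\eqref{eq:coercive} holds with $K=\max(4d^2,s)$.
\end{proof}

\section{Refined bounds for independent neighbors}\label{sec:refined}

In a triangle-free graph, the colors of the neighbors of a vertex become independent once all other colors are fixed. This section collects the two facts about independent variables that we need. Let $Y_1,\dots,Y_k$ be independent random elements of $[q]$. For a function $h$ of these variables, write
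\[
\cE(h):=\sum_{i=1}^k\E\Var\big(h\mid(Y_j)_{j\ne i}\big).
\]

The first lemma is an inequality of Hardy type. Its constant does not depend on how likely the color $c$ is to appear.

\begin{lemma}\label{lem:hardy}
Let $c\in[q]$ satisfy $\pr[Y_i=c]<1$ for all $i$. Let $n$ be the number of indices $i$ with $Y_i=c$, and put $\lambda:=t\,\E n$. Then for every $h$,
\[
\lambda\,\E[w^nh^2]\le\frac{19}{13}\Big(\frac25\,\E h^2+\cE(h)\Big).
\]
\end{lemma}

\begin{proof}
Put $p_i:=t\,\pr[Y_i=c]$. Take independent variables $X_i\in\{0,1\}$ and $Y_i'\in[q]$ with
\[
\pr[X_i=1]=p_i,\qquad\pr[Y_i'=c']=\frac{\pr[Y_i=c']-p_i\one_{c'=c}}{1-p_i}.
\]
We may realize $Y_i$ as $c$ if $X_i=1$, and as $Y_i'$ otherwise. Then $\pr[X=0\mid Y]=w^n$, and so $\E[w^nh^2]=\E[\one_{X=0}h^2]$.

Condition on $Y'$, and regard $h$ as a function of those $X_i$ with $p_i>0$. Expand it in the orthonormal basis
\[
\chi_I:=\prod_{i\in I}\frac{X_i-p_i}{\sqrt{p_i(1-p_i)}},
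\]
with coefficients $\hat h(I)$. We have $\pr[X=0]\,\chi_I(0)^2=\pr[X=\one_I]$. The Cauchy--Schwarz inequality therefore gives
\[
\pr[X=0]\,h(0)^2\le\E\Big[\frac1{2/5+\sum_iX_i}\Big]\sum_I\Big(\frac25+|I|\Big)\hat h(I)^2.
\]
Now average over $Y'$. The sum $\sum_I\hat h(I)^2$ averages to $\E h^2$. The sum $\sum_I|I|\hat h(I)^2$ averages to $\sum_i\E\Var(h\mid Y',(X_j)_{j\ne i})$. This is at most $\cE(h)$, because $(Y_j)_{j\ne i}$ is determined by $Y'$ and $(X_j)_{j\ne i}$. Furthermore,
\[
\E\Big[\frac1{2/5+\sum_iX_i}\Big]=\int_0^1r^{-3/5}\prod_i\big(1-p_i(1-r)\big)\,\mathrm dr\le J(\lambda):=\int_0^1r^{-3/5}e^{-\lambda(1-r)}\,\mathrm dr.
\]

It remains to show that $P(\lambda):=\lambda J(\lambda)\le19/13$ for all $\lambda\ge0$. Integration by parts gives $\lambda J'=1-(\lambda+\frac25)J$, and hence
\[
P'(\lambda)=1-\Big(\lambda-\frac35\Big)J(\lambda).
\]
At a zero of $P'$ we have $J'=-J/\lambda$, and so $P''=-3J/(5\lambda)<0$. Thus $P'$ has at most one zero, and it changes sign from positive to negative there. Next,
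\[
J(1.9)=e^{-1.9}\sum_{j\ge0}\frac{1.9^j}{j!\,(j+0.4)}<0.1496\cdot5.121<\frac{10}{13},
\]
since the terms with $j\le7$ add up to less than $5.12$ and the others to less than $0.001$. So $P'(1.9)>0$. It follows that the supremum of $P$ equals its supremum over those $\lambda\ge1.9$ with $P'(\lambda)\ge0$. For such $\lambda$ we have $P(\lambda)\le\lambda/(\lambda-\frac35)\le19/13$.
\end{proof}

The second lemma lets us replace the number of available colors by its mean, even when it is multiplied by an arbitrary weight $h^2$.

\begin{lemma}\label{lem:conc}
Let $A$ be a function of $Y_1,\dots,Y_k$ that changes by at most $1$ when one variable is changed. Then for every $h$,
\[
\E\big[|A-\E A|\,h^2\big]\le3\sqrt k\,\big(\E h^2+\cE(h)\big).
\]
\end{lemma}

\begin{proof}
Put $B:=|A-\E A|$. Then $\E B\le\sqrt{\Var A}\le\sqrt k$, and $B$ also changes by at most $1$ when one variable is changed. Let
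\[
B_i:=\E[B\mid Y_1,\dots,Y_i]-\E[B\mid Y_1,\dots,Y_{i-1}],
\]
so that $|B_i|\le1$. Let $h_i$ be $h$ evaluated with $Y_i$ replaced by an independent copy. Averaging over $Y_i$ first shows that $\E[B_ih_i^2]=0$. Also, $\sum_i\E(h-h_i)^2=2\cE(h)$. Hence
\[
\Cov(B,h^2)=\sum_i\E\big[B_i(h^2-h_i^2)\big]\le2(\E h^2)^{1/2}\sum_i\big(\E(h-h_i)^2\big)^{1/2}\le\sqrt{2k}\,\big(\E h^2+\cE(h)\big).
\]
Adding $\E B\cdot\E h^2\le\sqrt k\,\E h^2$ gives the result.
\end{proof}

\section{Proof of the expanded theorem for triangle-free graphs}\label{sec:tf}

We first prove the asymmetric inequality for a single star.

\begin{proposition}\label{prop:star}
Consider an instance with slack $s=0.31\Delta\ge10$ on a triangle-free graph of maximum degree at most $\Delta$. There is $\eta=O(\Delta^{-1/2})$, depending only on $\Delta$, such that for every vertex $v$ of degree $d\ge1$ and every $g$,
\[
\sum_{u\in N(v)}\ip{Q_vg}{Q_ug}\ge-\Big(\frac35+\eta\Big)\|Q_vg\|^2-\frac{0.9975+\eta}{d}\sum_{u\in N(v)}\Big(\frac25\|Q_ug\|^2+S_u\Big).
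\]
\end{proposition}

\begin{proof}
Write $h_u:=Q_ug$. Since $N(v)$ is an independent set, the laws $\pi_u$ for $u\in N(v)$ depend only on the colors outside $N(v)$. Given those colors, the variables $\sigma_u$ with $u\in N(v)$ are independent with laws $\pi_u$. Put
\[
T(c):=\sum_{u\in N(v)}\pi_u(c),\qquad\text{so that}\qquad T(c)\le\Delta\delta\le4\quad\text{and}\quad\sum_cT(c)=d.
\]

\emph{Separating the center from its neighbors.}
By Lemma~\ref{lem:pair},
\begin{equation}\label{eq:star1}
\sum_{u\in N(v)}\ip{Q_vg}{Q_ug}\ge t\,\E\Big[D_v\cdot\sum_{u\in N(v)}D_u\Big]-C_0\delta^2\Big(d\|Q_vg\|^2+\sum_{u\in N(v)}\|h_u\|^2\Big).
\end{equation}
For each color $c$, the AM--GM and Cauchy--Schwarz inequalities give
\begin{align*}
t\Big|D_v(c)\sum_uD_u(c)\Big|&\le\frac35\,\frac{D_v(c)^2}{\pi_v(c)}+\frac5{12}\,t^2\pi_v(c)\Big(\sum_uD_u(c)\Big)^2\\
&\le\frac35\,\frac{D_v(c)^2}{\pi_v(c)}+\frac5{12}\,t\,\pi_v(c)T(c)\sum_u\pi_u(c)\,h_u(\sigma^{u\to c})^2.
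\end{align*}
For $u\in N(v)$, define $n^u(c)$ and $A^u$ like $n_v(c)$ and $A_v$ in~\eqref{eq:pi}, but ignoring the neighbor $u$. Then $A^u\ge s$ and $A_v\ge A^u-1\ge(1-\delta)A^u$. Therefore
\[
\pi_v(c)\le\frac{w^{n^u(c)}}{(1-\delta)A^u}.
\]
None of $T(c)$, $n^u(c)$ and $A^u$ depends on $\sigma_u$, so summing over $c$ against $\pi_u(c)$ amounts to averaging over $\sigma_u$. Using also~\eqref{eq:Dnorm}, we obtain
\begin{equation}\label{eq:star2}
t\,\E\Big[D_v\cdot\sum_uD_u\Big]\ge-\frac35\|Q_vg\|^2-\frac5{12(1-\delta)}\sum_{u\in N(v)}\E\Big[\frac{t\,T(\sigma_u)\,w^{n^u(\sigma_u)}}{A^u}\,h_u^2\Big].
\end{equation}

\emph{Bounding the contribution of one neighbor.}
Fix $u\in N(v)$, and condition on all colors outside $N(v)\setminus\{u\}$. Write $c:=\sigma_u$, $n:=n^u(c)$ and $A:=A^u$. We are now in the setting of Section~\ref{sec:refined}, with the $d-1$ independent variables $\sigma_{u'}$, $u'\in N(v)\setminus\{u\}$. Let $\E'$ denote the conditional expectation, and let $\cE$ refer to the conditional measure.

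We estimate $\E'A$ by the usual convexity argument, as in~\cite{DF,GMP}. Put $\Phi:=\sum_{c'}\phi_v(c')$, so that $\Phi\ge d+0.31\Delta\ge1.31d$. We use that $1-x\ge e^{-x/(1-\delta)}$ for $x\in[0,\delta]$, then Jensen's inequality, and finally $\sum_{c'}\phi_v(c')T(c')\le d$. This gives
\[
\E'A=\sum_{c'}\phi_v(c')\prod_{u'\in N(v)\setminus\{u\}}\big(1-t\pi_{u'}(c')\big)\ge\sum_{c'}\phi_v(c')\,e^{-T(c')/(1-\delta)}\ge\Phi\,e^{-d/((1-\delta)\Phi)}.
\]
Consequently
\begin{equation}\label{eq:avail}
\frac d{\E'A}\le\frac{e^{1/1.31}}{1.31}+O(\delta)\le1.638+O(\delta).
\end{equation}

Since $A\ge s$ always, we have $1/A\le1/\E'A+\delta^2|A-\E'A|$. Recoloring one neighbor of $v$ raises one term of $A$ by at most $1$ and lowers one term by at most $1$, so Lemma~\ref{lem:conc} applies to $A$. With $\lambda:=t\,\E'n$ we have $tT(c)\le\lambda+\delta$, and also $tT(c)\le4$. Lemmas~\ref{lem:hardy} and~\ref{lem:conc} and inequality~\eqref{eq:avail} now yield
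\begin{align*}
\E'\Big[\frac{t\,T(c)\,w^n}A\,h_u^2\Big]&\le\frac{\lambda\,\E'[w^nh_u^2]}{\E'A}+\delta^2\,\E'h_u^2+4\delta^2\,\E'\big[|A-\E'A|\,h_u^2\big]\\
&\le\Big(\frac{19}{13}\cdot\frac{1.638}d+\frac{O(\delta)}d+O\big(\delta^2\sqrt\Delta\big)\Big)\Big(\frac25\,\E'h_u^2+\cE(h_u)\Big).
\end{align*}
As $d\le\Delta$ and $\delta=O(1/\Delta)$, both error terms are $O(\Delta^{-1/2})/d$.

Finally we undo the conditioning. The average of $\cE(h_u)$ is $\sum_{u'\in N(v)\setminus\{u\}}\|Q_{u'}Q_ug\|^2$. This is at most $S_u$, because no such $u'$ is adjacent to $u$. We substitute into~\eqref{eq:star2} and note that
\[
\frac5{12}\cdot\frac{19}{13}\cdot1.638=0.9975.
\]
The error term in~\eqref{eq:star1} is absorbed by $\eta$, since $d\delta^2=O(1/\Delta)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:expanded}(a)]
Choose an integer $\Delta_0\ge33$ such that $\eta\le10^{-4}$ in Proposition~\ref{prop:star} whenever $\Delta\ge\Delta_0$, and assume $C\ge0.31\Delta_0$. An instance with slack $0.31\Delta+C$ also has slack $0.31\max(\Delta,\Delta_0)$. So we may assume that $\Delta\ge\Delta_0$ and $s=0.31\Delta$.

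Fix the root $o$ and put $\rho:=0.999$. If $o$ is isolated, then by~\eqref{eq:expand} the indicator function of $o$ is a suitable weight. Otherwise let $(x_k)_{k\ge0}$ be simple random walk on $G$ started at $o$, and define
\[
\omega(v):=\sum_{k\ge0}\rho^k\,\pr[x_k=v].
\]
Then $\omega(o)\ge1$, and the vertices at distance at least $R$ from $o$ have total weight at most $\rho^R/(1-\rho)=1000\rho^R$. This gives~\eqref{eq:weights}. Moreover, for every vertex $u$,
\begin{equation}\label{eq:green}
\sum_{v\in N(u)}\frac{\omega(v)}{\deg(v)}\le\frac{\omega(u)}\rho.
\end{equation}

We multiply~\eqref{eq:expand} by $\omega(v)$, apply Proposition~\ref{prop:star} and sum over $v$. By~\eqref{eq:green},
\begin{align*}
\sum_v\omega(v)\ip{Q_vg}{\cL g}&\ge\sum_v\omega(v)\Big(\Big(\frac25-\eta\Big)\|Q_vg\|^2+S_v\Big)-\frac{0.9975+\eta}\rho\sum_u\omega(u)\Big(\frac25\|Q_ug\|^2+S_u\Big)\\
&\ge\Big(\frac25\Big(1-\frac{0.9976}{0.999}\Big)-10^{-4}\Big)\sum_v\omega(v)\|Q_vg\|^2\\
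&\ge\frac1{2500}\sum_v\omega(v)\|Q_vg\|^2.
\end{align*}
This is~\eqref{eq:coercive} with $K=2500$.
\end{proof}

\section{Concluding remarks}\label{sec:conclusion}

The idea that carries both proofs is to give the Bochner inequality summable weights. Its estimates on colors and on the surrounding configuration remain in $L^2$, while its conclusion controls a sum over all vertices, which is what deterministic counting requires. We have not tried to optimize the additive constant $C$, and the value our proof gives in case (a) is very large. We end with some extensions and open questions.

\paragraph{List colorings.}
Theorem~\ref{thm:expanded} allows the $\phi_v$ to be indicator functions of lists, and its constants do not depend on the size of the palette. Hence Lemma~\ref{lem:cov} holds for list colorings of triangle-free graphs whenever every vertex $v$ has at least $\deg(v)+0.31\Delta+C$ colors. The corresponding statement holds for list edge colorings.

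\paragraph{The constant $1.31$.}
Our proof works for $q\ge\alpha\Delta+O(1)$ as soon as $e^{1/\alpha}/\alpha<\frac{12}5\cdot\frac{13}{19}$, whereas the classical bound $\alpha^*$ comes from the condition $e^{1/\alpha}/\alpha<1$. To reach every $\alpha>1$, the right-hand side would have to be $e$. One loss occurs in Lemma~\ref{lem:hardy}, where we take the worst value of $\lambda$ at each vertex separately. Another comes from allowing $Q_ug$ to depend arbitrarily on the other neighbors of $v$. We do not know whether Theorem~\ref{thm:main}(a) holds for every $\alpha>1$.

\paragraph{General graphs.}
Lemma~\ref{lem:pair} holds in every graph. We have used it in two extreme situations: when neighborhoods are independent sets, and when the edges are partitioned into cliques with each vertex in at most two of them. It would be interesting to prove a version of Proposition~\ref{prop:star} for arbitrary neighborhoods that is strong enough to match the bound $(1+1/e)\Delta$ known for the spectral gap~\cite{Yang}.

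\end{document}
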